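# Minimal chain recurrence classes of positive entropy for $C^1$-generic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension at least four, we construct an open set of $C^1$ diffeomorphisms whose generic element has uncountably many aperiodic chain recurrence classes of positive entropy. These classes are minimal quasi-attractors. They contain nontrivial continua and carry hyperbolic ergodic measures of positive entropy.

## 1. Introduction

For a $C^1$-generic diffeomorphism, a chain recurrence class containing a periodic orbit is a homoclinic class [BC]. The other classes are called *aperiodic*. Bonatti and Shinohara introduced flexible periodic points [BS1] in order to expel pieces of dynamics from a class. This became their tool for a basic problem of the theory: how complicated can an aperiodic class be?

The best results I know, all for locally generic diffeomorphisms, are the following.

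- Bonatti and Díaz [BD] constructed aperiodic classes in dimension at least three. They are odometers.
- Bonatti, Crovisier and Shinohara [BCS] showed that such odometers can carry hyperbolic measures, necessarily of zero entropy.
- Bonatti and Shinohara [BS2, BS3] used flexible points to construct, in dimension three, aperiodic classes that are minimal and expansive, minimal and not uniquely ergodic, transitive and not minimal, or not transitive.

To my knowledge, all previous examples are totally disconnected, and it was open whether an aperiodic class of a generic diffeomorphism can have positive entropy. The literature is quoted from memory.

A *quasi-attractor* is a chain recurrence class that is a decreasing intersection of attracting sets.

**Theorem A.** *Let $M$ be a closed manifold of dimension $d\ge4$, and let $h_0>0$. There are a nonempty open set $\mathcal U\subset\mathrm{Diff}^1(M)$ and a residual subset of $\mathcal U$ in which every $f$ has $2^{\aleph_0}$ chain recurrence classes $K$ with the following properties.*

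1. *$K$ is a quasi-attractor.*
2. *$K$ is minimal and contains no periodic point.*
3. *$K$ carries an ergodic measure with entropy greater than $h_0$ and with no zero Lyapunov exponent.*
4. *$K$ is not totally disconnected, and $f$ acts on its connected components as an odometer.*

By Katok's theory [K], no class of a $C^2$ diffeomorphism satisfies both (2) and (3).

The phenomenon occurs whenever the hypothesis behind the universal dynamics of [BD] holds. Let $\mathcal T$ be the set of diffeomorphisms having a periodic point whose derivative at the period is the identity.

**Theorem B.** *If $d\ge4$, there is a residual set $\mathcal R\subset\mathrm{Diff}^1(M)$ such that every $f\in\mathcal R\cap\overline{\mathcal T}$ satisfies the conclusion of Theorem A for some $h_0>0$.*

I do not settle dimension three.

**Idea of the proof.** We construct nested attracting periodic balls. Each ball is tiny at one moment of its period. For most of the period it is stretched along a normally hyperbolic disc, where it follows all itineraries of a horseshoe. A saddle then makes it tiny again, and it returns along a single heteroclinic orbit. The time needed to return is independent of the time spent near the disc, so almost no entropy is lost. The main task is to rebuild this whole mechanism, robustly, inside the new ball.

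Spreading a large diffeomorphism over many homothetic steps is an idea from [BD] and [BS1]. Self-reproducing properties are used in [BCDG]. Our return map is modelled on the Hénon-like maps that arise near homoclinic tangencies.

## 2. Tools

Maps and charts are $C^1$, and closeness refers to the $C^1$ topology unless stated otherwise. Put $k=d-2\ge2$, and let $D$ be the closed unit ball of $\mathbb R^k$. The index of a dominated splitting is the dimension of its dominated bundle.

We use standard hyperbolic theory, including shadowing and invariant manifolds for uniformly hyperbolic sequences of maps. We also use four published results.

**(T1)** [BC, H] For $f$ in a residual set $\mathcal G$, all periodic orbits are hyperbolic and their chain classes are their homoclinic classes. If two periodic orbits of $f$ lie in one class, an arbitrarily small perturbation makes the unstable manifold of the first meet the stable manifold of the second.

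**(T2)** [BDP, Lemma 1.9, Propositions 2.1 and 2.4] Let $L$ be a nontrivial basic set containing a saddle $q$, or the nontrivial homoclinic class of $q$. Let $\varepsilon>0$. Consider the periodic orbits in $L$ homoclinically related to $q$, of period above any given bound.

- If $L$ has no dominated splitting of index $j$, then along one of these orbits an $\varepsilon$-perturbation of the derivative has a nonreal pair of eigenvalues in positions $j,j+1$. Eigenvalues are ordered by increasing modulus, and no other eigenvalue has the modulus of this pair.
- If $L$ has no dominated splitting, then along one of these orbits an $\varepsilon$-perturbation of the derivative has a homothety as its product.

The lower bound on the period is harmless, since the remaining orbits are dense in $L$ and still have transitions in the sense of [BDP].

**(T3)** [BDK, Theorem 1] Suppose two saddles whose indices differ by one form a heterodimensional cycle, and one has a nontrivial homoclinic class. Then an arbitrarily small perturbation has a robust cycle between transitive hyperbolic sets containing their continuations.

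**(T4)** [HPS, Theorem 4.1] A closed normally hyperbolic invariant manifold persists under perturbation. It and its local unstable manifold vary continuously in the $C^1$ topology, and its invariant splitting varies continuously.

The following lemma contains Franks' lemma.

**Lemma 1.** *Let $S\subset M$ be compact. Let $g_0$ be defined near $S$, with $g_0=f$ and $\|Dg_0-Df\|<\varepsilon$ on $S$. For small $\varepsilon$, some diffeomorphism $O(\varepsilon)$-close to $f$ equals $g_0$ near $S$ and equals $f$ outside a prescribed neighbourhood of $S$. The constants are independent of $S,g_0$ and locally uniform in $f$.*

*Proof.* Within a small distance $\rho$ of $S$, the maps differ by at most $2\varepsilon\rho$. Interpolate with a cutoff whose gradient is $O(1/\rho)$. ∎

**Traps.** A *trap* $(B,\pi)$ for $f$ is a closed topological $d$-ball $B$ such that $B,\dots,f^{\pi-1}B$ are disjoint and $f^\pi B\subset\operatorname{int}B$. Write
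$$F=f^\pi|_B,\qquad U(f)=\bigcup_{0\le i<\pi}f^iB.$$
A chain class meeting $U(f)$ is contained in it. If $\theta$ is supported in $\operatorname{int}B$, replacing $f$ by $f\theta$ replaces $F$ by $F\theta$. We may therefore perturb $F$ directly.

**Length.** A diffeomorphism of $\mathbb R^d$ has *length at most $L$* if it is the time-one map of a compactly supported, time-dependent vector field $W_t$ with $\int_0^1\sup\|DW_t\|\,dt\le L$. Its support will mean that of the field. Length is subadditive under composition and invariant under conjugation by similarities. For every $\ell$, such a map is a product of $\ell$ diffeomorphisms satisfying
$$\|D\theta_i-\mathrm{Id}\|\le e^{L/\ell}-1.$$

## 3. Funnels

An embedding $H:D\to\operatorname{int}D$ is *marked* if it comes with:

- a hyperbolic set $\Lambda$, with one-dimensional unstable bundle, conjugate to a full shift on at least two symbols;
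- a fixed point $q\in\Lambda$;
- a hyperbolic fixed sink whose basin meets both branches of $W^u(q)$.

These conditions persist under perturbation.

**Definition.** A *funnel* in a trap consists of the following data in $\operatorname{int}B$.

**(F1)** A chart $V=(-\delta,\delta)\times D^+\times(-\delta,\delta)$, where $D^+\supset D$ is an open ball, in which
$$F(x,z,y)=(\alpha(z)x,\ H(z),\ \beta(z)y)\qquad\text{whenever }|\alpha(z)x|<\delta.\tag{1}$$
Here $H|_D$ is marked and $\alpha,\beta>0$. For some $b>1$ we require, on $D$,
$$\|(DH)^{\pm1}\|<b<\min\alpha,\qquad \max\alpha\cdot\max\beta<1.\tag{2}$$
We regard $q$ and $\Lambda$ as lying in the disc $\Delta=\{0\}\times D\times\{0\}$.

**(F2)** A fixed point $p\notin\Delta$ and a chart $(\xi,\zeta,\omega)\in\mathbb R\times\mathbb R^k\times\mathbb R$ centred at $p$, with
$$DF(p)=\operatorname{diag}(\lambda_+,A,\lambda_-),\qquad \lambda_+>1>\|A\|,\qquad 0<\lambda_-\|A^{-1}\|<1.$$

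**(F3)** A disc $\Sigma=\{(\sigma(z),z,0):z\in D\}\subset V$, disjoint from its forward iterates, with $F^j\Sigma\to p$ uniformly. The manifold $W^s(p)$ is transverse to $\{y=0\}$ along $\Sigma$. For all large $j$, all chords of $F^j\Sigma$ lie in the cone $|\omega|\le|(\xi,\zeta)|$.

The unstable dimensions of $p$ and $q$ in $M$ are one and two.

Write $\alpha_j=\prod_{i<j}\alpha\circ H^i$, and define $\beta_j$ similarly. Let $\Sigma_j\subset\{y=0\}$ be the graph over $D$ of $(\sigma\circ H^j)/\alpha_j$. Then $F^j\Sigma_j\subset\Sigma$. Since $\|D\log\alpha_j\|=O(b^j)$, the discs $\Sigma_j$ converge to $\Delta$ in the $C^1$ topology.

The discs $\Sigma_j$ ($j\ge1$) and $F^j\Sigma$ ($j\ge0$) are pairwise disjoint. Together with $\Delta$ and $p$, they form a compact set, the *skeleton*.

The funnel is *straight* if two further conditions hold. First, the chart at $p$ is a product of balls, and $F$ is given by $DF(p)$ whenever the resulting point lies in the chart. Second, some iterate $F^{j_0}$ maps a neighbourhood of $\Sigma$ into this chart by
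$$F^{j_0}(\sigma(w)+x,w,y)=\big(a_+(w)x,\ S(w),\ a_0(w)+a_-(w)y\big),\tag{3}$$
where $S$ is an embedding. By reflecting $\xi$ and $\omega$, we assume $a_\pm>0$.

A funnel, straight or not, survives any perturbation supported off its skeleton: shrink the charts, replace $\Sigma$ by some $\Sigma_j$, and increase $j_0$.

To keep track of entropy, fix a finite alphabet $\mathcal A$ and open sets $Y_a\subset M$, $a\in\mathcal A$, with disjoint closures. For nonempty $I\subset\{0,\dots,\pi-1\}$, the funnel is *$I$-coded* if the alphabet of $\Lambda$ is $\mathcal A^I$ and every $x\in\Lambda$ with zeroth symbol $(a_i)_{i\in I}$ satisfies $f^i(x)\in Y_{a_i}$ for all $i\in I$.

**Lemma 2.** *Suppose $f_0$ has an $I$-coded funnel. It has a neighbourhood $\mathcal W$ in which the trap, $p,q,\Lambda$ and the coding persist, and such that:*

*(a) every $f\in\mathcal W$ is approximated by maps $g$ with a straight funnel whose $p,q,\Lambda$ are these continuations;*

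*(b) if $W^u(p_f)$ meets the stable manifold of another hyperbolic periodic orbit, then $g$ can be chosen to keep such an intersection.*

*Proof.* **Linearization.** Shrink $V$ away from $p$. Extend $H$ to a diffeomorphism of $S^k$, using the disc theorem. Extend $\alpha,\beta$ so that pointwise
$$\alpha>\max(1,\|DH\|),\qquad 1/\beta>\max(1,\|(DH)^{-1}\|).$$
Formula (1) now defines a map $\hat F_0$ of $\mathbb R\times S^k\times\mathbb R$ whose zero section is normally hyperbolic. Near that section, a cone around $\partial_x$ is strictly invariant.

Fix closed balls $D^-\subset\operatorname{int}D$ and $D_1\subset D^+$ with $D\subset\operatorname{int}D_1$ and $H(D_1)\subset\operatorname{int}D^-$. Fix a thin box $V_1=[-\delta_1,\delta_1]\times D_1\times[-\delta_1,\delta_1]$. Replacing $\Sigma$ by some $\Sigma_j$, assume that $\sigma$ is $C^1$-small.

For $f$ near $f_0$, interpolation gives a map $\hat F$ close to $\hat F_0$ and equal to $F$ near $V_1$. By (T4), it has an invariant sphere, which we parametrize by $z$. Choose tubular coordinates whose $x$ and $y$ directions are smooth approximations of the invariant normal lines. Along the sphere, $D\hat F$ is then as close as we wish to the derivative of a map of the form (1). Lemma 1 makes $\hat F$ equal to such a map near the sphere, by an arbitrarily small perturbation.

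Transfer this perturbation to $F$ with a fixed cutoff, keeping $F=\hat F$ on $V_1$. The new $H$ is $C^1$-close to the old one, and the new $\alpha,\beta$ are $C^0$-close to the old ones. Thus (F1) holds. Similarly, make $F$ linear near $p$ in a chart adapted to its invariant subspaces. Condition (F2) persists.

**The disc $\Sigma$.** By (T4) and transversality, the local unstable manifold $W$ of the sphere meets $W^s(p)$ along a disc $\Sigma^*$ close to the part of $\Sigma$ over $D^-$. This disc is disjoint from its forward iterates, since only finitely many of them need checking.

The chord condition also persists. Indeed, $DF(p)$ maps the cone strictly into itself. The condition is therefore inherited under iteration in a fixed convex neighbourhood of $p$, and for one fixed large iterate it is open.

Extend $\Sigma^*$ to a sphere $\hat\Sigma\subset W$ close to the zero section. For large $j$, the sphere $\hat F^{-j}\hat\Sigma$ lies in the linearized region, inside $\{y=0\}$. Its tangent spaces avoid the invariant cone around $\partial_x$. Its projection to $S^k$ is thus a covering, and hence a diffeomorphism because $k\ge2$.

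Take its part over $D$ as the new $\Sigma$. The first $j$ iterates of this disc stay in $V_1$ and lie over $D^-$. They are therefore iterates under $F$, and the last lies in $\Sigma^*$. This proves (F3).

**Straightening.** For large $j$, the chord condition makes $F^j\Sigma$ a $C^1$ graph over the $\zeta$ coordinate inside $\{\xi=0\}$. Pull $\partial_\omega$ back to a line field $e$ along $\Sigma$. It is tangent to $W^s(p)$ but not to $\Sigma$, so it is transverse to $\{y=0\}$. By (2), its pullback to $\Sigma_i$ tends uniformly to the direction $\partial_y$ as $i\to\infty$. Likewise, the image of $\partial_x$ along $F^j\Sigma$ tends to the direction $\partial_\xi$.

Fix large $i,j$ and consider $F^{i+j}$ near $\Sigma_i$. Precompose it with a shear fixing $\{y=0\}$ and sending $\partial_y$ to a $C^1$ approximation of the pullback of $e$. Postcompose it with a shear fixing $\{\xi=0\}$ and sending a $C^1$ approximation of the image direction of $\partial_x$ to $\partial_\xi$. By Lemma 1, these are realized by small perturbations of $F$, near $\Sigma_i$ and $F^{j-1}\Sigma$, which change no orbit in the skeleton.

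With $i,j$ fixed, the approximations can be arbitrarily good. Along $\Sigma_i$, the resulting map then has the values of a map of the form (3), and an arbitrarily close derivative. One more application of Lemma 1 gives (3). Finally, shrink the charts away from the supports and increase $i,j$. This proves (a).

**Keeping a connection.** For $f_0$, a fundamental domain of $W^u(p)$ close to $p$ is disjoint from the skeleton. If $V_1$ and $\mathcal W$ are small, a fixed neighbourhood of this domain misses all the skeletons just constructed.

The connection in (b) has a point $w$ in that neighbourhood. As $g\to f$, the two invariant manifolds have points converging to $w$, whose respective half-orbits do not return to a small fixed ball about $w$. A small push in this ball restores the connection and preserves the funnel. ∎

## 4. Renormalizing the map on the disc

**Lemma 3.** *Let $H$ be marked, let $z_*\in W^s_{\rm loc}(q)$, and let $\iota(z)=z_*+r'z$, with $r'>0$ and $\iota(2D)\subset\operatorname{int}D$. There is $\rho>0$ with the following property.*

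*For every embedding $\Phi:D\to\rho D$, there are a compactly supported diffeomorphism $\varphi$, arbitrarily close to the identity, and vectors $v_0,v_1$ such that the maps*
$$h=\varphi\Phi H^N\iota,\qquad H_i=h+v_i\quad(i=0,1)$$
*on $2D$ satisfy $|h|,|v_i|\le1/8$. Moreover, for every large even $n$ and all sufficiently large $N$:*

*(a) $H_1$ has a fixed point $z_1$ attracting $2D$, with $\|DH_1(z_1)\|<1$.*

*(b) $H_0$ is marked, with a horseshoe $\Lambda'$ whose symbols are the words $(w_n,\dots,w_{N-n-1})$ in the alphabet of $\Lambda$.*

*(c) If $z\in\Lambda'$ has this word as its zeroth symbol, the segment $(H^i\iota z)_{n\le i<N-n}$ shadows a segment of $\Lambda$ with that itinerary. The corresponding unstable directions are also close. Both errors tend to zero as $n\to\infty$, uniformly in $N$.*

*Proof.* Let $z_s$ be the sink of $H$. The hypersurface $W^s_{\rm loc}(q)$ cuts a small ball about $z_*$ into two sides. By the inclination lemma, the basin of $z_s$ accumulates on $z_*$ from both sides.

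Choose $v_1$ and $\rho$ small, so that $\iota(v_1+2\rho D)$ lies in the basin and $\iota(8\rho D)$ lies in that small ball. The map $H_1$ sends $2D$ into $v_1+2\rho D$, where its derivative tends uniformly to zero as $N\to\infty$. This proves (a).

Put $\Phi_0=\iota\circ(v_0+\varphi\Phi)$. First arrange that $\Phi_0(z_s)=z_*$ and $\Phi_0(q)\notin W^s_{\rm loc}(q)$. Then change $v_0$ slightly so that $\Phi_0(z_s)$ lies in the basin, on the side opposite to $\Phi_0(q)$.

Since $W^u(q)$ is connected and accumulates on $z_s$, some $z_u\in W^u(q)$ satisfies $\Phi_0(z_u)\in W^s_{\rm loc}(q)$. A further small change of $\varphi$ makes $\Phi_0W^u(q)$ transverse to $W^s_{\rm loc}(q)$ at this point.

Consider the reference sequence
$$\dots,H^{-1}z_u,\ z_u,\ \Phi_0z_u,\ H\Phi_0z_u,\dots$$
for the sequence of maps $\dots,H,\Phi_0,H,\dots$. As for a transverse homoclinic orbit, transversality gives it a uniformly hyperbolic splitting that converges at both ends to the splitting at $q$.

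Denote the symbol of $q$ by $0$. To a word $w$ of length $N-2n$, associate this block:

1. Apply $\Phi_0$ to $z_u$, and iterate $H$ for $n/2$ steps.
2. Jump to a segment of $\Lambda$ with itinerary $0^{n/2}w0^{n/2}$, preceded and followed by zeros.
3. Jump to $H^{-n/2}z_u$ and follow its orbit to $z_u$.

Concatenations of blocks are pseudo-orbits with almost invariant hyperbolic splittings. Their hyperbolicity constants are uniform, and their errors tend to zero as $n\to\infty$. Each is therefore shadowed by a unique nearby orbit, which is hyperbolic. Different sequences of words give different orbits, because the one-symbol cylinders of $\Lambda$ are separated. This gives a horseshoe for $H^N\Phi_0$. The embedding $v_0+\varphi\Phi$ carries it to a horseshoe of $H_0$ satisfying (c).

It remains to complete the marking. Choose a small closed ball $Q$ about $z_s$ with $\Phi_0Q$ in the basin. For large $N$, the map $H^N\Phi_0$ contracts $Q$ into itself, so it has a sink attracting $Q$.

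Both branches of $W^u(q)$ contain $H^2$-orbits tending to $z_s$. Hence some compact arc of $W^u(q)$ has $z_u$ in its interior and both endpoints in $\operatorname{int}Q$. Consider the fixed point of $H^N\Phi_0$ given by the zero word. Along its orbit, local unstable manifolds have uniform size and converge, as $n\to\infty$, to those of the reference sequence. Pushing forward a fixed number of steps shows that its unstable manifold approximates the chosen arc. Both branches therefore meet $Q$. ∎

## 5. A model return map

A diffeomorphism with a funnel is a *seed* if $p,q$ form a heterodimensional cycle and belong to nontrivial basic sets such that, for each $1\le j<d$, one of these two sets has no dominated splitting of index $j$.

A *stage* $(\mathcal V,B,\pi,I)$ consists of a nonempty open subset $\mathcal V$ of a neighbourhood given by Lemma 2, such that for all $f\in\mathcal V$ the points $p_f,q_f$ lie in one chain class with no dominated splitting. Shrinking $\mathcal V$ gives another stage.

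**Lemma 4.** *Every neighbourhood of an $I$-coded seed contains the open set of a stage with the same $B,\pi,I$.*

*Proof.* Apply (T2) and Lemma 1 on $d-1$ distinct periodic orbits of large period in the two basic sets. This creates nonreal eigenvalues in positions $j,j+1$ for every $j$. The perturbations are arbitrarily small and supported away from the cycle. The orbits remain in the continuations of the basic sets.

Now apply (T3). On the resulting open set, $p$, $q$ and all these orbits lie in one chain class. Their eigenvalues exclude domination of every index. ∎

Let $T_0(X,Z,Y)=(-Y,Z,X)$ on $\mathbb R\times\mathbb R^k\times\mathbb R$.

**Lemma 5.** *There is a constant $C_0=C_0(d)$ with the following property. Let $h:2D\to\frac18D$ be an embedding and $|v_0|,|v_1|\le1/8$. Suppose that $H_0=h+v_0$ is marked and that $H_1=h+v_1$ satisfies Lemma 3(a). Let $s,t>0$ and $x_*,y_*$ be functions on $2D$ such that:*

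- **(M1)** *$\|s\|_{C^1},\|x_*\|_{C^1}\le1/100$, and $t\circ h^{-1}$ and $y_*\circ h^{-1}$ have extensions $\tilde t,\tilde y_*$ to $\mathbb R^k$ of $C^1$ norm at most $1$;*
- **(M2)** *$12\max t<\min s$ and $\max s\cdot\max\|(Dh)^{\pm1}\|<1$.*

*On $B'=\{|x-x_*(z)|\le10s(z),\ z\in2D,\ |y|\le11\}$, define*
$$P(x,z,y)=\Big(\frac{x-x_*(z)}{s(z)},\ h(z),\ y_*(z)+t(z)y\Big).\tag{4}$$
*Then there is $\theta$ of length at most $C_0$, supported in the ball of radius $100$, such that $R=\theta T_0P$ maps $B'$ into its interior. Any diffeomorphism having a trap with return map $R$ is a seed. Its funnel has disc map $H_0$ and multipliers $\alpha'=1/(s\circ H_0)$ and $\beta'=t$.*

*Proof.* Let $q'$ be the marked saddle of $H_0$. Choose functions $\psi_1,\psi_2:\mathbb R\to[0,1]$ and $v:\mathbb R\to\frac38D$, with universally bounded derivatives, taking these constant values on $[i-\frac14,i+\frac14]$:

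| $i$ | 0 | 1 | 2 | 3 | 4 |
|---|---|---|---|---|---|
| $\psi_1$ | 0 | 1 | 1 | 0 | 1 |
| $\psi_2$ | 0 | 1 | 0 | 0 | 1 |
| $v$ | $v_0$ | $v_1$ | $q'-h(z_1)$ | $v_0$ | $v_1$ |

After $P$, perform the following operations in order.

1. Replace $Y$ by $Y-\tilde y_*(Z)-\tilde t(Z)\psi_1(X)$.
2. Replace $Z$ by $Z+v(X)$.
3. Apply $T_0$, and call the resulting coordinates $(x',z',y')$.
4. In each $(x',y')$-plane, twist about the five points $(0,i)$. Each twist is a clockwise quarter-turn on the disc of radius $7s(z')$ and is supported in the disc of radius $8s(z')$.
5. Add $x_*(z')+s(z')\psi_2(y')$ to $x'$.

After fixed cutoffs, operations 1, 2 and 5 have bounded length by (M1). Operation 4 is generated by fields of the form
$$s(z')\,W_0\big((x',y'-i)/s(z')\big),$$
cut off for $|z'|>1$, where $W_0$ is a fixed compactly supported planar field. Their derivatives are bounded however small $s$ is. Since $T_0$ is an isometry, the composition has the form $\theta T_0$ with $\theta$ of bounded length.

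**Trapping.** Use the coordinate $X=(x-x_*(z))/s(z)$ on $B'$. After operation 1, we have $|Y|\le12\max t<\min s$. After operation 4, we have $|x'|\le8s(z')$. The final point therefore satisfies $|X'|\le9$, $|z'|\le1/2$ and $|y'|\le10$. Thus $R(B')\subset\operatorname{int}B'$.

Put $z'=h(z)+v(i)$. Whenever $|X-i|\le6s(z')$, direct substitution gives
$$R(X,z,y)=\Big(\psi_2(i)+\frac{X-i}{s(z')},\ z',\ i+t(z)\big(y-\psi_1(i)\big)\Big).\tag{5}$$

**The funnel.** For $i=0$, formula (5) is (1), with $\delta=5$. The inequalities (2) follow from (M2).

For $i=1$, we get a fixed point $p'=(1,z_1,1)$ with derivative $\operatorname{diag}(1/s,Dh,t)$ evaluated at $z_1$. It satisfies (F2). Its stable manifold contains $B'\cap\{X=1\}$.

Take $\Sigma'=\{1\}\times D\times\{0\}$. Its forward iterates lie near $y=1$, so they miss $\Sigma'$. They are graphs over subsets of the $z$-space and converge to $p'$. By domination at $p'$, their Lipschitz constants eventually satisfy $L_{j+1}\le cL_j+o(1)$ with $c<1$. Hence $L_j\to0$, which proves (F3).

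**The cycle.** Identify $q'$ with $(0,q',0)$. The segments $[0,4]\times\{(q',0)\}$ and $[0,4]\times\{(z_1,1)\}$ lie in $W^u(q')$ and $W^u(p')$ respectively. Thus $(1,q',0)$ connects $q'$ to $p'$. The other three branches give
$$(2,z_1,1)\mapsto(0,q',2),\qquad (3,q',0)\mapsto(0,q',3),\qquad (4,z_1,1)\mapsto(1,z_1,4).$$
These are a connection from $p'$ to $q'$, a homoclinic orbit of $q'$, and a homoclinic orbit of $p'$.

**Absence of domination.** We add to $\theta$ a rotation about each of the two homoclinic points $(0,q',3)$ and $(1,z_1,4)$, cut off in a tiny ball. These rotations have bounded length. They preserve the trapping, the funnel, the cycle and both homoclinic orbits.

Let $w$ be either point. Suppose the associated saddle has a gap in modulus after its $j$-th eigenvalue. There is then a unique $j$-plane $E_j$ at $w$ whose forward images converge to the invariant subspace below the gap. There is also a unique $(d-j)$-plane $E'_j$ whose backward images converge to the subspace above the gap. A dominated splitting of index $j$ on the orbit closure requires such a gap, and must equal $E_j\oplus E_j'$ at $w$.

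These planes form two partial flags. Choose orthonormal bases with
$$E_j=\langle e_1,\dots,e_j\rangle,\qquad E'_j=\langle e'_{j+1},\dots,e'_d\rangle.$$
Postcomposition with a rotation at $w$ rotates the second flag and leaves the first unchanged. Choose the rotation to send $e_i'$ to $\pm e_{\tau(i)}$, where $\tau$ is the transposition $(1,\ d-1)$ for $p'$ and $(d-1,\ d)$ for $q'$.

Both homoclinic orbits are now transverse, so they lie in basic sets. The orbit homoclinic to $p'$ excludes domination of indices $1,\dots,d-2$. The other excludes index $d-1$. ∎

## 6. The inductive step

For $f$ in a stage, let $J(f)$ be the minimum integral of the logarithm of the unstable Jacobian, over invariant probability measures on the $f$-orbit of $\Lambda_f$. The unstable bundle here is two-dimensional. The function $J$ is continuous.

Fix $\gamma,\chi>0$. Call a stage *good* if $|I|/\pi>\gamma$ and $J>\chi$ throughout it.

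**Proposition 6.** *Let $(\mathcal V,B,\pi,I)$ be a good stage, let $f\in\mathcal V\cap\mathcal G$, let $C$ be the class of $q_f$, and let $\eta>0$. Every neighbourhood of $f$ contains the open set of a good stage $(\mathcal V',B',\pi',I')$ such that $B'\subset\operatorname{int}B$, $\pi'$ is a proper multiple of $\pi$, and for every $g\in\mathcal V'$:*

*(i) $U'(g)=\bigcup_{0\le i<\pi'}g^iB'$ lies in the open $\eta$-neighbourhood of $C$;*

*(ii) for every $x\in B'$, the open $\eta$-neighbourhood of $\{g^ix:0\le i<\pi'\}$ contains $C$.*

*Proof.* Since $C$ is a chain class, there is $\delta_0>0$ such that every $\delta_0$-pseudo-orbit of $f$ beginning and ending within $\delta_0$ of $C$ stays within $\eta/2$ of $C$.

Our perturbations will have total size $O(\varepsilon)$, with a constant depending only on $f$ and $\pi$. Choose $\varepsilon$ so small that they stay in $\mathcal V$, in the prescribed neighbourhood, and within $\delta_0$ of $f$.

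**Step 1: a long orbit from $p$ to $q$.** By (T1), $C$ is the homoclinic class of $q$. By (T2), it contains a periodic point $o\in B$, different from $q$ and homoclinically related to it, along whose orbit $DF$ is $\varepsilon$-close to matrices with product $\kappa\,\mathrm{Id}$. Here we use charts from a fixed finite atlas. Going around twice if necessary, assume $\kappa>0$. Call this circuit a *turn*.

Choose a transverse heteroclinic orbit from $o$ to $q$ whose $f$-orbit has a finite piece that is $\eta/2$-dense in $C$. This is possible because $o$ and any finite collection of transverse homoclinic points of $q$ lie in a common basic set.

These objects persist. By (T1) and Lemma 2, an arbitrarily small perturbation gives, in addition, a straight funnel and an orbit from $p$ to $o$. Pick a point $w$ of this orbit close to $p$, so that it lies outside the skeleton.

By the inclination lemma, there are points $w_\ell\in W^s(q)$ tending to $w$ whose orbits follow that of $w$, make $\ell$ turns near $o$, and then follow the transverse orbit to $q$. Push $w$ to $w_\ell$ inside a fixed small ball off the skeleton. The size of the push tends to zero. Shrink the funnel charts to avoid this ball.

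We obtain an $F$-orbit $(u_i)_{i\in\mathbb Z}$ from $p$ to $q$, and an integer $m$, with these properties:

- The point $u_0=(\xi_0,0,0)$ lies in the chart at $p$ and is independent of $\ell$.
- The point $u_m=(0,z_*,y_0)\in V$ is within $\delta_0/2$ of $C$, and $z_*\in W^s_{\rm loc}(q)$. By moving $w_\ell$ slightly in $W^s(q)$, we ensure $y_0\ne0$.
- Between them are an initial segment, $\ell$ turns, and a final segment. The initial and final segments have fixed lengths and converge as $\ell\to\infty$. The final segment follows the $\eta/2$-dense piece.

Since $y_0\ne0$, the orbit misses $\Delta$. It also misses the rest of the skeleton, which lies in $W^s(p)$. Let $\Gamma$ be the compact union of the skeleton and the points $u_i$ with $i\notin[0,m]$.

Once $\ell$ is fixed below, choose small disjoint balls $O_0,\dots,O_m$ about $u_0,\dots,u_m$, and a neighbourhood $\mathcal N$ of $\Gamma$ disjoint from them. The perturbations in Steps 2–4 are supported in $O_0\cup\dots\cup O_{m-1}$.

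**Step 2: prescribing the transition.** By Lemma 1, an $O(\varepsilon)$-perturbation makes $F$ affine in charts near $u_0,\dots,u_{m-1}$, with linear part $\kappa\,\mathrm{Id}$ over each turn. For large $\ell$, we can also make the linear parts over the initial and final segments equal to their limits $A_1,A_2$. Reflecting one $\zeta$ coordinate if necessary, assume $\det(A_2A_1)>0$.

For small $r>0$, put $r'=\kappa^\ell r$. Introduce exit and entrance coordinates by
$$u_0+r(X,Z,Y),\qquad u_m+r'(x,z,y).$$
In these coordinates $F^m=A_2A_1$.

Choose a compactly supported $\theta^0$ of finite length such that $\theta^0A_2A_1=T_0$ on the ball of radius $100$. It is independent of $\ell$ and $r$.

Let $\theta$ have length at most $C_0+1$ and support in that ball. Factor $\theta\theta^0$ into $\ell$ maps whose derivatives are within $O(1/\ell)$ of the identity. Insert the $i$-th factor after the $i$-th turn, conjugated by the affine map from that location to the entrance coordinates. This affine map has linear part a scalar multiple of $A_2$. Thus every inserted map is $O(1/\ell)$-close to the identity, uniformly in $r$ and $\theta$.

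Fix $\ell$ large. For all sufficiently small $r$, the supports lie in the disjoint regions where $F$ is affine. We have proved:

> $(*)$ For every $\theta$ of length at most $C_0+1$ supported in the ball of radius $100$, an $O(\varepsilon)$-perturbation in $O_0\cup\dots\cup O_{m-1}$ makes $F^m=\theta T_0$ on that ball.

**Step 3: passing through the funnel.** We choose $r$ small, then $j$ large, then $n$ large, and finally $N$ large.

Starting at the entrance, apply (1) for $N$ steps, then (3), then the linear map at $p$ for $j$ steps. Put
$$\iota(z)=z_*+r'z,\qquad w=H^N\iota(z),\qquad \Phi=r^{-1}A^jS.$$
The resulting map from entrance to exit has exactly the form (4), with $h=\Phi H^N\iota$ and
$$s=\frac{r}{r'\lambda_+^ja_+(w)\,\alpha_N(\iota z)},\qquad
x_*=\frac{\sigma(w)+\xi_0/(\lambda_+^ja_+(w))}{r'\alpha_N(\iota z)},$$
$$t=\frac{r'}r\lambda_-^ja_-(w)\,\beta_N(\iota z),\qquad
y_*=\frac{\lambda_-^j}{r}a_0(w)+\frac{y_0}{r'}\,t.$$

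For large $j$, the set $\Phi(D)$ is small enough for Lemma 3. That lemma supplies $\varphi,v_0,v_1$. Acting by $\varphi$ on the $Z$ coordinate commutes with $T_0$ and, after a cutoff, has length less than one. Using the spare unit of length in $(*)$, we may therefore take $h=\varphi\Phi H^N\iota$.

We check (M1) and (M2). Put $a=\min\alpha>b$. With $r,j$ fixed, the formulas give
$$\max s=O(a^{-N}),\qquad \|s\|_{C^1}+\|x_*\|_{C^1}=O((b/a)^N),$$
$$\|(Dh)^{\pm1}\|=O(b^N),\qquad \frac{\max t}{\min s}=O\big((\max\alpha\,\max\beta)^N\big).$$
By (2), these estimates give everything except the extensions in (M1).

To extend $t\circ h^{-1}$, multiply $\beta_N$ by a fixed cutoff supported in $\operatorname{int}D$ and equal to one on $\iota(2D)$. Compose with $H^{-N}$ on $H^N(D)$ and extend by zero. The resulting function has $C^1$ norm $O((b\max\beta)^N)$, which tends to zero. The remaining factors in $t$ and the embedding $\varphi\Phi$ are fixed, so $\|\tilde t\|_{C^1}\to0$.

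For the first term of $y_*$, take a fixed compactly supported extension of $a_0\circ S^{-1}$. As a function of $Z$, that term then has $C^1$ norm
$$O\big(\lambda_-^j(r^{-1}+\|A^{-j}\|)\big).$$
This is independent of $N$ and small for large $j$, by (F2). Thus (M1) and (M2) hold.

Let $B'\subset O_m$ be the ball of Lemma 5. We must check that the computed passage is valid on $B'$ and avoids the supports of the perturbations. On $B'$ the exit coordinate satisfies $|X|\le10$. The displacement from $\Sigma$ at time $N$ is therefore $O(\lambda_+^{-j})$ in $x$ and $O((\max\beta)^N)$ in $y$. So (1), (3) and the linear formula all apply.

Fix a large integer $L$, depending only on $\mathcal N$ and the funnel, before choosing $r$. With our order of choices, the orbit of any point of $B'$ is successively:

- near $u_{m+1},\dots,u_{m+L}$;
- near $\Delta$, until time $N-L$;
- near $\Sigma_L,\dots,\Sigma,\dots,F^{j_0+L}\Sigma$;
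- near $p$, until the last $L$ steps;
- near $u_{-L},\dots,u_{-1}$.

Hence it stays in $\mathcal N$ between entrance and exit.

**Step 4: the new seed.** Use $(*)$ to insert the map given by Lemma 5. The ball $B'$ returns into its interior after
$$\pi'=\pi(N+j_0+j+m)$$
iterates. Its intermediate $F$-iterates lie in $\mathcal N\cup O_0\cup\dots\cup O_{m-1}$ and miss $B'$. Thus $(B',\pi')$ is a trap, and the perturbed diffeomorphism is a seed.

For $n\le i<N-n$, points of $F^iB'$ have both normal coordinates at most $\delta b^{-n}$. By Lemma 3(c), for large $n$ the new funnel is coded by
$$I'=\{\pi i+l:\ n\le i<N-n,\ l\in I\}.$$
As $N\to\infty$, we have $|I'|/\pi'\to|I|/\pi>\gamma$.

Next we estimate $J$. Choose $\chi_1>\chi$ below the value of $J$ for the old horseshoe. Along all sufficiently long segments of that horseshoe, the average logarithmic unstable Jacobian exceeds $\chi_1$ by a fixed margin.

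On the new horseshoe, the unstable Jacobian in our coordinates is $\alpha'\,\|Dh|_{E^u}\|$. The functions $\log\alpha'$ and $-\log s$ have the same invariant integrals, and $1/s\ge\mathrm{const}\cdot\alpha_N\circ\iota$. For large $n$, Lemma 3(c) therefore gives
$$J'\ge\frac{\chi_1\pi N-\mathrm{const}}{\pi'},$$
where $J'$ is the value for the new horseshoe and the constant is independent of $N$. This exceeds $\chi$ for large $N$.

**Step 5: conclusion.** Every orbit segment from $B'$ back to $B'$ is a $\delta_0$-pseudo-orbit of $f$ with endpoints within $\delta_0$ of $C$. This proves (i). Every such segment visits all the small balls $O_i$, so it follows the dense piece chosen in Step 1. This proves (ii).

Conditions (i), (ii) and $J'>\chi$ are open. Lemma 4 now gives the required stage. ∎

## 7. Proofs of the theorems

### The first stage

Choose an alphabet of even cardinality with $\log|\mathcal A|>h_0$. Take an orientation-preserving Smale horseshoe map with $|\mathcal A|$ legs on a small stadium $Q\subset\frac1{100}D$, with the usual sink in one cap. If $k>2$, take its product with a contraction. Choose the derivative on the legs to be diagonal and constant up to signs. Every orbit outside the stable set of the horseshoe tends to the sink, so the map is marked.

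Let $v_0=0$ and $|v_1|=1/8$. Precompose the horseshoe map with an embedding of $2D$ into a small neighbourhood of $Q$ which is the identity on $Q$ and has very small derivative on $v_1+\frac1{50}D$. Call the result $h$. Then $H_0$ is marked and $H_1$ satisfies Lemma 3(a).

Take $x_*=y_*=0$ and constants $0<t\ll s\ll1$. Lemma 5 gives an orientation-preserving embedding $R$ of a box into itself. By the disc theorem, it extends to a compactly supported diffeomorphism of finite length. Placing this in a chart of $M$ gives a seed $f_0$ with $\pi=1$.

Choose a metric that is Euclidean in the coordinates $(X,z,y)$. On the marked horseshoe, $Df_0$ is diagonal, and the logarithms of the moduli of its entries are constants
$$\lambda_1^0\ge\lambda_2^0>0>\lambda_3^0\ge\dots\ge\lambda_d^0.$$
Put $S_j^0=\lambda_1^0+\dots+\lambda_j^0$. Fix $C_1$ bounding both the topological entropy and $\log\|\wedge^jDf\|-S_j^0$, for all $j$, on a neighbourhood of $f_0$.

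Let $\tau>0$ be small, to be specified below. Take the sets $Y_a$ to be small neighbourhoods of the one-symbol cylinders, so that for $f$ near $f_0$,
$$\log\|\wedge^jDf\|<S_j^0+\tau\quad\text{on }\overline Y:=\bigcup_a\overline{Y_a}.\tag{6}$$
Set $I=\{0\}$, $\gamma=1-\tau$ and $\chi=S_2^0-\tau$. Lemma 4 gives a good stage on which these bounds hold. Let $\mathcal U$ be its open set.

### A tree of traps

Call a stage produced by Proposition 6 a *child* of the original stage. After shrinking open sets, we can obtain two children with disjoint trapping regions.

Indeed, construct one child and choose $f\in\mathcal G$ in its open set. The class $C$ of the parent's saddle $q_f$ misses $U'(f)$. Otherwise it would be contained in $U'(f)$, where all periods are multiples of $\pi'>\pi$. Apply Proposition 6 to the parent again, at $f$, with $\eta<\frac12\operatorname{dist}(C,U'(f))$. By (i), the two regions are disjoint for the resulting maps, if these are close enough to $f$.

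We now construct families $\mathcal P_n$ of pairwise disjoint open sets, each refining the previous family and having dense union in $\mathcal U$. Every member of $\mathcal P_n$ carries $2^n$ good stages, two disjoint children of each stage at the previous level, constructed with $\eta\le1/n$. In any nonempty open subset of a member of $\mathcal P_{n-1}$, finitely many applications of Proposition 6 produce such an open set. A maximal disjoint family of them therefore serves as $\mathcal P_n$.

Let $f$ belong to the residual set $\bigcap_n\bigcup\mathcal P_n$. It has an infinite binary tree of traps. Each branch $(B_n,\pi_n,I_n)$ determines a nonempty compact set
$$K=\bigcap_nU_n(f).$$
Different branches give disjoint sets. We verify the four properties.

### Minimality and quasi-attraction

Every forward orbit in $K$ enters every $B_n$. By (i) and (ii), it is $2/n$-dense in $U_n(f)$. So every forward orbit is dense in $K$. It follows that $f(K)=K$ and that $K$ is minimal.

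The chain class containing $K$ lies in every $U_n(f)$, so it equals $K$. Finally, $K$ is the decreasing intersection of the attracting sets of these traps.

### Entropy

Let $\mu_n$ be the $f$-invariant probability measure obtained from the uniform Bernoulli measure on the marked horseshoe of level $n$. A subsequence converges to an invariant measure $\mu$ on $K$.

Choose a finite partition $\mathcal Q$ with $\mu$-null boundaries that places the sets $\overline{Y_a}$ in different atoms. By the coding, the $\mathcal Q$-itinerary of a point of the level-$n$ horseshoe determines its symbols. Hence
$$h_{\mu_n}(f,\mathcal Q)\ge\frac{|I_n|}{\pi_n}\log|\mathcal A|>(1-\tau)\log|\mathcal A|.$$
The entropy of this fixed partition is upper semicontinuous at $\mu$, so
$$h_\mu(f)\ge(1-\tau)\log|\mathcal A|.\tag{7}$$
In particular, the minimal set $K$ contains no periodic point.

### A hyperbolic ergodic component

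For an invariant measure $\nu$, let $S_j(\nu)$ be the integral of the sum of its $j$ largest Lyapunov exponents. This function is upper semicontinuous, because
$$S_j(\nu)=\inf_{L\ge1}\frac1L\int\log\|\wedge^jDf^L\|\,d\nu.$$
Since all stages are good, we obtain $S_2(\mu)\ge S_2^0-\tau$ and $\mu(\overline Y)\ge1-\tau$.

For an ergodic component $\nu$ of $\mu$, put $e(\nu)=\tau+C_1\nu(M\setminus\overline Y)$. By (6), we have $S_j(\nu)\le S_j^0+e(\nu)$. Thus
$$E(\nu):=S_2^0+e(\nu)-S_2(\nu)$$
is nonnegative, and its mean over the ergodic decomposition is at most $(2+C_1)\tau$. The second and third largest exponents of $\nu$ satisfy
$$S_2(\nu)-S_1(\nu)\ge\lambda_2^0-E(\nu),\qquad S_3(\nu)-S_2(\nu)\le\lambda_3^0+E(\nu).$$
So $\nu$ is hyperbolic whenever $E(\nu)<g_*:=\min(\lambda_2^0,-\lambda_3^0)$.

By Markov's inequality, the other components have total weight at most $(2+C_1)\tau/g_*$. They contribute at most $C_1(2+C_1)\tau/g_*$ to the entropy. Choose $\tau$ so that
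$$(1-\tau)\log|\mathcal A|-C_1(2+C_1)\tau/g_*>h_0.$$
Then (7) shows that some hyperbolic ergodic component has entropy greater than $h_0$.

### Topology

Recording which ball $f^iB_n$ contains a point gives a factor map from $K$ onto the odometer $\varprojlim\mathbb Z/\pi_n\mathbb Z$. Its fibres are nested intersections of closed balls. They are connected, and hence are exactly the components of $K$. If all were points, $K$ would be an odometer, contradicting (7). This completes the proof of Theorem A. ∎

### Proof of Theorem B

Let $g\in\mathcal T$ have a point of period $n$ with $Dg^n=\mathrm{Id}$. By Lemma 1, we may assume that $g^n$ is the identity near this point. A perturbation of size $O(1/\ell)$ makes $g^n$, on a smaller ball, a rotation by $2\pi/\ell$ in one coordinate plane. A tiny ball off the axis then has $\ell$ disjoint images under this rotation.

Factor the compactly supported extension of the initial map $R$ into $\ell$ maps that are $O(1/\ell)$-close to the identity. Insert them successively in these balls, conjugated by compatible similarities. This produces a trap of period $\pi=n\ell$ whose return map is conjugate to $R$. Thus seeds accumulate on $g$.

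For such a seed, choose the sets $Y_a$ as before, and take $I=\{0\}$, $\gamma=(1-\tau)/\pi$ and $\chi=(S_2^0-\tau)/\pi$. Lemma 4 gives good stages arbitrarily close to it. The preceding proof applies to these stages, with the measure estimates carried out for $f^\pi$ on the trap. It gives the conclusion of Theorem A with $h_0/\pi$ in place of $h_0$.

Let $\mathcal O$ be the union of the open sets of all these stages. By second countability, the conclusion holds on a residual subset of $\mathcal O$. Since $\overline{\mathcal T}\subset\overline{\mathcal O}$ and $\partial\mathcal O$ is nowhere dense, Theorem B follows. ∎
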